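\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\et}{\text{\'et}}
\newcommand{\MU}{\mathrm{MU}}
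\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\LMod}{\mathrm{LMod}}
\newcommand{\mm}{/\!\!/}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The strict units of $T(n)$-local ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the strict units of an arbitrary $T(n)$-local $\E_\infty$-ring, at every prime and every height $n\geq1$, in terms of its tilt and the \'etale cohomology of its stack of Lubin--Tate points. The cohomology of the same stack computes the strict $p$-power torsion of its Picard spectrum and the connective part of its discrepancy spectrum. For the $K(n)$-local rings attached to $p$-divisible groups, the answer is the cohomology of a Newton stratum with coefficients in symmetric powers of the \'etale Tate module.
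\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and Main Results}

In classical algebra, Kummer theory ties the units of a commutative ring to its \'etale cohomology. In homotopical algebra, the natural substitute for the group of units in such a statement is the connective spectrum of \emph{strict units}
\[\G_m(R)=\Map(\Z,\gl R),\]
whose points are the $\E_\infty$-maps $\Sph[t^{\pm1}]\to R$. It deloops to the strict Picard spectrum $\Map(\Z,\pic R)$, and it governs the twists of $R$-cohomology by ordinary cohomology classes.

Chromatic calculations of $\G_m$ have rested on two tools. At height one, $\G_m(R)$ is the fiber of the power operation $\theta$ (cf. \cite{CL}, \cite[\S4]{LL}). At height $n$, the Lubin--Tate theory of an algebraically closed field $L$ has strict units $L^\times\oplus\Z_p[n+1]$. This was announced by Hopkins and Lurie and proved by Burklund, Schlank and Yuan \cite{BSY}. Li and Luecke \cite{LL} combined the two tools to study $\TMF$, whose $K(2)$-localization is built from such Lubin--Tate theories by homotopy fixed points, and they suggested looking for a new method at higher heights. Neither tool applies directly to a ring such as $L_{K(2)}E_3$.

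In this paper we give a formula for all $T(n)$-local rings. Fix a prime $p$ and a height $n\geq1$. Let $k=\overline{\F}_p$, let $E$ be the height $n$ Lubin--Tate theory of $k$, and let $\m$ be the Landweber ideal. Every perfect $k$-algebra $A$ has a Lubin--Tate theory $E(A)$ with $\pi_0E(A)/\m=A$. Let $\cL$ be the full subcategory of $\E_\infty$-rings spanned by the $E(A)$; its morphisms need not be $E$-linear. A $T(n)$-local $\E_\infty$-ring $R$ has a functor of points
\[X_R\colon\cL\to\mathrm{Spaces},\qquad E(A)\mapsto\Map_{\mathrm{CAlg}}(R,E(A)).\]
We regard $X_R$ as a perfect higher stack over the moduli of formal groups of height $n$.

Let $\Z/p^r(1)$ be the sheaf of height $n$ roots of unity, $E(A)\mapsto\pi_0\Map(\Sigma^n\Z/p^r,\gl E(A))$. It is constant on $E$-algebras, and the stabilizer group $\Aut(E)$ acts on it through the cyclotomic character of \cite{CSY2}. Put
\[\RG(X_R;\Z/p^r(1))=\lim_{R\to E(A)}\RG_{\et}(\Spec A;\Z/p^r(1)),\]
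and define cohomology with coefficients in $\Z_p(1)$ by passing to the limit over $r$. Finally, let $R^\flat=\lim_{x\mapsto x^p}\pi_0R/p$ be the tilt of $R$. Our main result is as follows.

\begin{introthm}\label{ThmA}
For every $T(n)$-local $\E_\infty$-ring $R$ there are natural equivalences
\[\Map(\Z/p^r,\pic R)\simeq\tau_{\geq0}\Sigma^{n+1}\RG(X_R;\Z/p^r(1)).\]
Consequently $\pi_i\G_m(R)\cong H^{n+1-i}(X_R;\Z_p(1))$ for $i\geq2$, and there is an exact sequence
\[0\to\pi_1\G_m(R)\to H^n(X_R;\Z_p(1))\to(R^\flat)^\times\to\pi_0\G_m(R)\to H^{n+1}(X_R;\Z_p(1))\to P,\]
in which $P=\pi_0\Map(\Z[1/p],\pic R)$ is a $\Z[1/p]$-module.
\end{introthm}

No evenness, flatness or finiteness is assumed of $R$. By chromatic fracture, the strict units of any $L_n^f$-local ring are a finite limit of rational terms and of terms described by Theorem~\ref{ThmA}.

The stack $X_R$ can be determined for the rings that come from $p$-divisible groups. Let $R_0$ be a reduced, Noetherian, $F$-finite $\F_p$-algebra. Let $G_0$ be a nonstationary $p$-divisible group of dimension one over $R_0$, whose identity component has height exactly $n$. Let $R$ be Lurie's oriented deformation ring of $G_0$ \cite[\S6]{ECII}. We call $R$ the \emph{ring of a Newton stratum} if $\pi_0R/\m=R_0$. Examples are $L_{K(n)}E_h$ for $h\geq n$ (cf. \cite[\S4]{BMR}), and the $K(n)$-localized sections, over affine \'etale charts, of the sheaves defining topological modular and automorphic forms \cite{ECII,BL}.

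\begin{introthm}\label{ThmB}
Let $R$ be the ring of a Newton stratum, and let $\cT$ be the Tate module of the \'etale quotient of $G_0$. The following table lists the homotopy groups of $\G_m(R)$ in positive degrees. The degree is shown on the right, and $j\geq0$.
\begin{align*}
&H^0_{\et}\big(R_0;\Sym^j(\cT)\otimes\Z_p(1)\big)&&[n+1-2j]\\
&H^1_{\et}\big(R_0;\Sym^j(\cT)\otimes\Z_p(1)\big)&&[n-2j].
\end{align*}
The group $\pi_0\G_m(R)$ contains $(R_0^\flat)^\times$, and the quotient embeds into the entry of degree $0$ with cokernel contained in a $\Z[1/p]$-module.
\end{introthm}

The case $R=L_{K(1)}E_2$ answers the question raised in \cite[\S6.3]{LL}; see Corollary~\ref{cor:question}.

Behind these formulas is a descent theorem. Call $R\to S$ an \emph{arc cover} if, for every map $R\to E(A)$, there is an arc cover $A\to A'$ of perfect rings in the sense of Bhatt--Mathew \cite{BM} such that $R\to E(A')$ extends over $S$. Following Ando, Hopkins and Rezk \cite{AHR}, in the form used in \cite{BCSY}, define the connective \emph{discrepancy spectrum}
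\[\delta(R)=\tau_{\geq0}\fib\big((\gl R)_{(p)}\to L_n^f(\gl R)_{(p)}\big).\]

\begin{introthm}\label{ThmC}
On $T(n)$-local $\E_\infty$-rings, the following hold.
\begin{enumerate}
\item The functors $\Map(\Z/p^r,\pic(-))$ and $\delta$ satisfy arc hyperdescent. Conversely, if $\Map(\Z/p,\gl(-))$ satisfies descent along every base change of $R\to S$, then $R\to S$ is an arc cover.
\item There is a natural equivalence $\delta(R)\simeq\tau_{\geq0}\RG(X_R;\mathcal I)$. Here $\mathcal I$ is a sheaf of spectra with homotopy sheaves in degrees $0\leq t\leq n$, and $\pi_t\mathcal I$ is locally constant with stalk $\Hom(\pi_{n-t}\Sph,\Q_p/\Z_p)$.
\end{enumerate}
\end{introthm}

For $R=E$, part (2) is the theorem of Barthel, Carmeli, Schlank and Yanovski \cite{BCSY} that $\delta(E)$ is the connective cover of the $n$-fold suspension of the Brown--Comenetz spectrum. We use that case as an input.

\subsection{Proof Strategy and Organization}

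The chromatic Nullstellensatz \cite{BSY} maps every $T(n)$-local ring to some $E(A)$ by a map that detects nilpotence. This does not suffice for descent: one of the maps used there is $E[t]\to E[t^{\pm1}]\times E$, along which even idempotents fail to descend. That map can be replaced. The main difficulty is to prove descent along two other steps of the construction, namely tensoring with $\MU$ and killing an odd class.

We do this by leaving the category of $\E_\infty$-rings. Strict torsion Picard elements are controlled by functors that make sense on $\E_e$-algebras for finite $e$, where they are truncated and preserve filtered colimits (Section~\ref{sec2}). We then show that each of the two maps becomes descendable over a filtered colimit of descendable $\E_m$-algebras (Section~\ref{sec3}). Section~\ref{sec4} constructs the covers, Section~\ref{sec5} treats the rings $E(A)$, and Section~\ref{sec6} assembles Theorems~\ref{ThmA} and~\ref{ThmC}. Theorem~\ref{ThmB} is proved in Section~\ref{sec7}.

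Several ideas are borrowed. Playing the cells of an $\E_m$-quotient against a vanishing line is Burklund's method for Moore spectra \cite{Bur}. The small object argument of Section~\ref{sec4} and the Thom spectra of Section~\ref{sec5} are adapted from \cite{BSY}. The truncatedness arguments go back to \cite{AHR}, and the splitting argument of Section~\ref{sec7} follows \cite[\S2.7]{ECIII}. The closest earlier statement valid for general rings is the higher Kummer theory of \cite{BCSY}, which identifies strict roots of unity with higher Galois extensions but does not compute either. We also recall an announcement by Burklund, Clausen and Levy that the $T(n)$-local and $K(n)$-local spheres have the same Galois group. It is related to Corollary~\ref{cor:sphere}, and we do not use it.

From now on, \emph{ring} means $T(n)$-local $\E_\infty$-ring, unless the ring is said to be perfect or is otherwise visibly discrete. Modules, tensor products, colimits and Picard spectra are $T(n)$-local, except in Section~\ref{sec3}. We write $\map$ for the mapping spectrum and $\Map$ for its connective cover. Sheaves on large sites are taken in a larger universe.

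\section{Facts about descent for strict Picard elements}\label{sec2}

Let $\mathcal D$ be a stable presentably symmetric monoidal $\infty$-category. For a map $\one\to T$ with fiber $I_T$, we call $T$ \emph{descendable} if $I_T^{\otimes r}\to\one$ is null for some $r$. If $T$ is an $\E_{e+1}$-algebra, Dunn additivity makes the Amitsur complex $T^{\otimes\bullet+1}$ an augmented cosimplicial $\E_e$-algebra. For commutative $T$ it is the \v Cech nerve.

\begin{lem}\label{lem:modules}
Let $e\geq2$, let $A$ be an $\E_e$-algebra, and let $T$ be an $\E_{e+1}$-algebra in $\mathcal D$. Suppose that either
\begin{enumerate}
\item[(a)] the composite $I_T^{\otimes r}\to\one\to A$ is null for some $r$, or
\item[(b)] the functor $T\otimes-$ is conservative and preserves limits.
\end{enumerate}
Then $\LMod_A\to\Tot\LMod_{A\otimes T^{\otimes\bullet+1}}$ is an equivalence of $\E_{e-1}$-monoidal $\infty$-categories.
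\end{lem}
\begin{proof}
We apply the opposite of \cite[Corollary 4.7.5.3]{HA}. Each Beck--Chevalley square is the tensor product of $\one\to T$ with a map of algebras, so it is adjointable. It remains to check that $T\otimes-$ is conservative on $\LMod_A$ and preserves the totalizations that it splits. This is clear under (b).

Under (a), the identity of $\LMod_A$ is a retract of the functor of tensoring with the cofiber of $I_T^{\otimes r}\to\one$. That functor has a finite filtration with quotients $I_T^{\otimes i}\otimes T\otimes-$, which gives conservativity. It also shows that if $T\otimes N^\bullet$ is split, then $N^\bullet$ is quickly converging in the sense of \cite[\S2]{Mat}. Its totalization is then preserved by every exact functor.
\end{proof}

Call a $p$-local spectrum \emph{acyclic} if $L_n^f$ annihilates it. Finite spectra of type $>n$ are acyclic, and so are bounded above spectra with $p$-power torsion homotopy groups. Write $C_n^fX=\fib(X\to L_n^fX)$. There is a tower of generalized Moore spectra $V_\alpha$ of type $n+1$, with bottom cell in degree $0$, such that
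\begin{equation}\label{eq:Cnf}
C_n^fX\simeq\colim_\alpha\map(V_\alpha,X)
\end{equation}
for all $p$-local $X$ (cf. \cite{HSt}). For a connective acyclic spectrum $M$, put
\[F_M(R)=\Map(M,\pic R).\]

\begin{lem}\label{lem:Phi}
Let $V$ be a finite connective acyclic spectrum. There is an integer $e\geq2$ such that, for every ring $R$, the functor $F_V$ extends to a functor $\Phi$ from $\E_e$-$R$-algebras to spaces with the following properties.
\begin{enumerate}
\item The values of $\Phi$ are $e$-truncated.
\item In the situation of Lemma~\ref{lem:modules}, $\Phi(A)\simeq\Tot\Phi(A\otimes T^{\otimes\bullet+1})$.
\item The functor $\Phi$ preserves filtered colimits.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $d\geq2$ and a $(d-1)$-connected finite pointed complex $W$ with $\Sigma^\infty W\simeq\Sigma^dV$. Let $e=d+2$. For an $\E_e$-algebra $A$, the space $\Pic(A)$ of invertible left modules is a grouplike $\E_{d+1}$-space. Define
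\[\Phi(A)=\Map_*(W,B^d\Pic(A))\simeq\Map_{\E_d}(\Omega^dW,\Pic(A)).\]
This is a loop space, and it agrees with $F_V(A)$ when $A$ is commutative.

The space $\Omega\Pic(A)$ is a union of components of $\Omega^\infty A$, and $W$ is connected. Hence for $i>d$ we have
\[\pi_i\Phi(A)\cong[\Sigma^{i-d-1}W,\Omega^\infty A]\cong[\Sigma^{i-1}V,A]=0,\]
because $A$ is $L_n^f$-local. This proves (1). The second formula for $\Phi$ shows that it preserves limits of Picard spaces, which gives (2).

For (3), choose a finite spectrum $U$ of type $n$ with an $\E_{e+1}$-algebra structure \cite[Theorem 1.3]{Bur}. By (2), in case (b), we have $\Phi(A)\simeq\Tot\Phi(A\otimes U^{\otimes\bullet+1})$. Totalizations of uniformly truncated spaces commute with filtered colimits, so it suffices to treat each functor $A\mapsto\Phi(A\otimes U^{\otimes j})$ with $j\geq1$. Tensoring with $U$ carries $T(n)$-local filtered colimits to filtered colimits of spectra, and every module spectrum over $A\otimes U^{\otimes j}$ is $T(n)$-local. So we are looking at ordinary Picard spaces of ring spectra. These commute with filtered colimits, because invertible modules are perfect (cf. \cite[\S2.4]{MS}). Since $W$ is finite, we are done.
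\end{proof}

\begin{defn}
A map of rings is \emph{good} if $F_V$ satisfies \v Cech descent along each of its base changes, for every finite connective acyclic $V$.
\end{defn}

\begin{prop}\label{prop:good}
\begin{enumerate}
\item Good maps are stable under base change and composition. If a composite $R\to S\to S'$ is good, then so is $R\to S$.
\item Good $R$-algebras are stable under filtered colimits. Hence good maps are stable under transfinite composition and arbitrary tensor products.
\item An $R$-algebra $S$ is good if it is descendable, or if $S\otimes_R-$ is conservative and preserves limits.
\item For every connective acyclic $M$, the functor $F_M$ satisfies descent along good maps.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) holds for the maps of universal descent of any one functor \cite[Lemma 3.1.2]{LZ}. Part (2) follows from Lemma~\ref{lem:Phi}(1) and (3). Part (3) follows from Lemma~\ref{lem:Phi}(2), since both hypotheses are stable under base change.

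For (4), formula \eqref{eq:Cnf} shows that every class in $\pi_i$ of an acyclic spectrum extends over some $\Sigma^iV_\alpha$. Killing homotopy groups in increasing degree, we build $M$ from the $V_\alpha$ by colimits of connective spectra. Thus $F_M$ is an iterated limit of the functors $F_{V_\alpha}$.
\end{proof}

\section{Descendable approximations}\label{sec3}

In this section tensor products are not localized. Let $B\to S$ be a map of commutative algebras in $\Z$-graded spectra, with fiber $I$. We call the grading the \emph{weight}, write $B(w)$ for the shift of $B$ to weight $w$, and take tensor products over $B$. A $B$-module is \emph{finite even} if it has a finite filtration with quotients $\Sigma^tB(w)$, $t$ even. Consider the following conditions.
\begin{enumerate}
\item[(i)] The homotopy of $S$ is even, and $S$ is the colimit of a sequence of $B$-modules $B\to P_1\to P_2\to\cdots$ with each $P_\alpha/B$ finite even.
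\item[(ii)] The map $B\to\Tot S^{\otimes\bullet+1}$ is an equivalence.
\item[(iii)] For every $\varepsilon>0$ there are a perfect $B$-module $Q$, a descendable map $B\to Q$ and a constant $b$ such that
\[H^s\big(\pi_{t,w}(Q\otimes S^{\otimes\bullet+1})\big)=0\qquad\text{for }s>\varepsilon(|t|+|w|)+b.\]
\end{enumerate}
For a map $g\colon G\to\one$, let $\one\mm_m g$ be the universal $\E_m$-algebra in which $g$ is given a nullhomotopy. It is the pushout of the two maps $\mathrm{Free}_{\E_m}(G)\to\one$ defined by $g$ and by $0$.

\begin{prop}\label{prop:approx}
Assume \textup{(i)--(iii)} and let $m\geq1$. There is an $\E_m$-$B$-algebra $T$ which is a filtered colimit of descendable $\E_m$-$B$-algebras, and for which $I^{\otimes(m+2)}\to B\to T$ is null.
\end{prop}
\begin{proof}
Take $T=B\mm_m(I^{\otimes(m+2)}\to B)$. It is the colimit of the algebras
\[T_\alpha=B\mm_m(J_\alpha^{\otimes(m+2)}\to B),\qquad J_\alpha=\fib(B\to P_\alpha).\]
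We fix $\alpha$ and show that $T_\alpha$ is descendable.

\emph{Step 1: a filtered lift.} For a $B$-module $X$, consider the filtered object
\[\nu X=\Tot\tau_{\geq\star}(X\otimes S^{\otimes\bullet+1}).\]
The functor $\nu$ is lax symmetric monoidal, so it takes values in modules over the filtered commutative algebra $\nu B$. Taking the colimit along the filtration sends $\nu X$ to $\Tot(X\otimes S^{\otimes\bullet+1})$. By (ii), this is $X$ when $X$ is perfect. We obtain a symmetric monoidal, colimit-preserving \emph{realization} functor from $\nu B$-modules to $B$-modules.

A \emph{cell of type $(s,t,w)$} is the free $\nu B$-module on a generator of filtration $t$, degree $t-s$ and weight $w$. Types add under tensor products, and suspension lowers $s$ by one. The module $\nu(\Sigma^tB(w))$ is a cell of type $(0,t,w)$.

By (i), every $S^{\otimes j}$ with $j\geq1$ has even homotopy, so $\nu$ preserves cofiber sequences of finite even modules. Therefore $\tilde J=\fib(\nu B\to\nu P_\alpha)$ is built from finitely many cells of type $(1,t,w)$. Choose $c\geq1$ with $|t|+|w|\leq c$ for all of them. Put
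\[\tilde G=\tilde J^{\otimes(m+2)},\qquad\tilde T=\nu B\mm_m(\tilde G\to\nu B),\qquad\tilde K=\fib(\nu B\to\tilde T).\]
The realization of $\tilde T$ is $T_\alpha$.

\emph{Step 2: counting cells.} Placing $\tilde G$ in degree one of an auxiliary increasing filtration gives an exhaustive filtration of $\tilde T$ whose associated graded is the free $\E_m$-algebra on $\Sigma\tilde G$. Its $j$-th quotient is
\[\big(\mathrm{Conf}_j(\mathbb R^m)_+\otimes(\Sigma\tilde G)^{\otimes j}\big)_{h\Sigma_j}.\]
The unordered configuration space is equivalent to a finite complex of dimension at most $mj$. So this quotient is built from finitely many objects $\Sigma^{a+j}\tilde G^{\otimes j}$ with $0\leq a\leq mj$. The resulting cells of $\tilde K$, for $j\geq1$, have
\[s=1+(m+2)j-j-a\geq j+1,\qquad|t|+|w|\leq(m+2)cj.\]
Put $C=(m+2)c$. It follows that $\tilde K^{\otimes r}$ is built, by a sequence of extensions, from cells with
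\begin{equation}\label{eq:cone}
s\geq r\qquad\text{and}\qquad|t|+|w|\leq Cs.
\end{equation}

\emph{Step 3: the vanishing line.} Choose $Q$ and $b$ in (iii) for $\varepsilon=1/(2C)$, and let $r>2b$. Homotopy classes of maps from a cell of type $(s,t,w)$ to $\nu Q$ form the group
\[\pi_{t-s,w}\Tot\tau_{\geq t}(Q\otimes S^{\otimes\bullet+1}).\]
The Postnikov tower filters this group by subquotients of $H^{s+i}(\pi_{t+i,w}(Q\otimes S^{\otimes\bullet+1}))$, $i\geq0$. For a cell satisfying \eqref{eq:cone} we have $s>\varepsilon(|t|+|w|)+b$. Since $\varepsilon<1$, all these cohomology groups vanish, and so does the group of maps. By induction on cells, every map $\tilde K^{\otimes r}\to\nu Q$ is null. No $\lim^1$ term arises in either step, because the vanishing just shown makes the relevant towers one degree higher surjective.

After realization, the composite $I_{T_\alpha}^{\otimes r}\to B\to Q$ is null. So $I_{T_\alpha}^{\otimes r}\to B$ factors through $I_Q\to B$, and a tensor power of the latter is null.
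\end{proof}

\begin{cor}\label{cor:approx}
Assume \textup{(i)--(iii)}. Let $R$ be a ring, and let $S'$ be the image of $S$ under a symmetric monoidal, colimit-preserving functor from graded $B$-modules to $T(n)$-local $R$-modules. Then $R\to S'$ is good.
\end{cor}
\begin{proof}
The hypothesis is stable under base change, so it suffices to prove descent along $R\to S'$ itself. Fix $V$, and let $\Phi$ and $e$ be as in Lemma~\ref{lem:Phi}. Let $T'$ be the image of the algebra $T$ of Proposition~\ref{prop:approx} for $m=e+1$. Consider the doubly augmented bicosimplicial space
\[\Phi\big(T'^{\,\otimes(i+1)}\otimes S'^{\,\otimes(j+1)}\big),\qquad i,j\geq-1.\]
For each $j\geq-1$, it is a limit diagram in $i$. Indeed, this holds for each descendable stage of $T'$ by Lemma~\ref{lem:Phi}(2), and it passes to the colimit by Lemma~\ref{lem:Phi}(1) and (3). For each $i\geq0$, it is a limit diagram in $j$ by Lemma~\ref{lem:Phi}(2), since $I_{S'}^{\otimes(m+2)}\to R\to T'$ is null. Exchanging the two limits, we see that it is also a limit diagram in $j$ for $i=-1$.
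\end{proof}

\subsection{The unit of $\MU$}

We use the following theorem of J.~Smith, which underlies the Hopkins--Smith form of the nilpotence theorem (cf. \cite[\S4]{HS} and the proof of \cite[Theorem 3.30]{Mat}). For every $\varepsilon>0$, there are a nonzero finite $p$-local spectrum $Y$ with torsion-free homology and a constant $b$ such that the Adams--Novikov $E_2$-term of $Y$ vanishes for $s>\varepsilon(t-s)+b$.

\begin{prop}\label{prop:E}
The map $\Sph_{T(n)}\to E$ is good.
\end{prop}
\begin{proof}
Take $B=\Sph_{(p)}$ and $S=\MU_{(p)}$, in weight zero. Conditions (i) and (ii) are classical. For (iii), let $Q=Y\otimes DY$. The comodule $\MU_*Q$ has a finite filtration by shifts of $\MU_*Y$, so it has a vanishing line of the same slope. The unit of $Q$ splits after tensoring with $\MU$, so $Q$ is descendable by the nilpotence theorem \cite{DHS}. Hence $\Sph_{T(n)}\to L_{T(n)}\MU$ is good.

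The ring $L_{T(n)}\MU\simeq L_{K(n)}\MU$ is $L_n$-local, and $L_n\Sph\to E$ is descendable by the theorem of Hopkins and Ravenel \cite[Chapter 8]{Rav}. So $L_{T(n)}\MU\to L_{T(n)}(\MU\otimes E)$ is descendable. The composite of these two good maps factors through $E$, and Proposition~\ref{prop:good}(1) applies.
\end{proof}

\subsection{Killing an odd class}

Write $E\{z_i\}$ for the free $T(n)$-local commutative $E$-algebra on a class of degree $i$. Strickland \cite[Theorems 1.1 and 3.2]{Str} shows that each $E^*B\Sigma_w$ is finite free and even, and that $\bigoplus_wE^0B\Sigma_w$ is a polynomial ring under the transfer product, with finitely many generators in each weight $w\geq1$. He also shows that $\pi_0E\{z_0\}$ is a completed polynomial ring.

\begin{prop}\label{prop:odd}
The augmentation $E\{z_{-1}\}\to E$ is good.
\end{prop}
\begin{proof}
Let $B$ be the graded version of $E\{z_{-1}\}$, with $z_{-1}$ in weight one, and let $S=E$, in weight zero. Each weight piece of $B$ is a finite free $E$-module \cite[Proposition 3.17]{Rez}. The bar construction is finite in each weight, so $S\otimes S$ needs no localization. It is the graded free algebra on $z_0$, with weight $w$ piece $L_{K(n)}E[B\Sigma_w]$.

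For (i), we construct $P_\alpha$ with cells of weight at most $\alpha$ and with $S/P_\alpha$ in weights $>\alpha$, starting from $P_0=B$. The weight $\alpha+1$ piece of $S/P_\alpha$ agrees with that of $S\otimes(S/P_\alpha)$, hence with that of $S\otimes S$. It is finite free and even, and attaching the corresponding cells gives $P_{\alpha+1}$. Condition (ii) holds because $I^{\otimes j}$ lies in weights $\geq j$.

For (iii), take $Q=B$. The cosimplicial ring $\pi_*S^{\otimes\bullet+1}$ is the cobar complex of $\pi_*(S\otimes S)$, whose comultiplication is induced by $z_0\mapsto z_0\otimes1+1\otimes z_0$. This comultiplication is dual to the transfer product. By Strickland's theorem, the cohomology is an exterior algebra over $E_*$ on classes with $s=1$, finitely many in each positive weight. Let $b$ be the number of generators of weight less than $1/\varepsilon$. A product of $s$ distinct generators has weight at least $(s-b)/\varepsilon$, which is (iii).

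Now apply Corollary~\ref{cor:approx} to the functor $X\mapsto L_{T(n)}\bigoplus_wX_w$.
\end{proof}

\section{Covers by Lubin--Tate theories}\label{sec4}

We recall three facts. For an $E$-algebra $R$, the tilt $R^\flat$ agrees with $\lim_{x\mapsto x^p}\pi_0R/\m$.
\begin{enumerate}
\item[(L1)] The functor $E(-)$ from perfect $k$-algebras to $E$-algebras is fully faithful and left adjoint to $(-)^\flat$ \cite[\S2]{BSY}. By \cite[Theorem 5.0.2]{ECII}, a morphism in $\cL$ is a map of perfect rings together with an isomorphism of formal groups. So the objects of $\cL$ under $E(A)$ form the category $\Perf_A$ of perfect $A$-algebras, and pushouts in $\cL$ are pushouts of rings.
\item[(L2)] For an $E$-algebra $R$ and a perfect $k$-algebra $A$, reduction modulo $\m$ identifies the maps $\pi_0R\to\pi_0E(A)$ of algebras with power operations with the $k$-algebra maps $\pi_0R/\m\to A$. This is the cofreeness theorem \cite[\S3]{BSY}; see also \cite{Rez2}.
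\item[(L3)] There is a map $E\{z_0\}\to E(A_0)$ which induces the colimit perfection on $\pi_0(-)/\m$ \cite[\S5]{BSY}.
\end{enumerate}

\begin{lem}\label{lem:free}
Let $R\to S$ be a map of even $E$-algebras on whose homotopy $p,u_1,\dots,u_{n-1}$ is a regular sequence. If $\pi_0S/\m$ is free over $\pi_0R/\m$ on a basis containing $1$, then $R\to S$ is good.
\end{lem}
\begin{proof}
Lifting the basis gives a map $\bigoplus R\to S$ which is an equivalence modulo $\m$, and hence an equivalence. So the unit splits as a module map, and $S$ is descendable.
\end{proof}

The lemma applies to the map in (L3), since the perfection of a polynomial ring over $k$ is free over it on the monomials with exponents in $[0,1)$. It also applies to $E(A)\to E(A')$ when $A'=A[y]/(y^p-y-a)$ is an Artin--Schreier extension.

\begin{thm}\label{thm:cover}
Every ring admits a good map to $E(A)$ for some perfect $k$-algebra $A$.
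\end{thm}
\begin{proof}
By Proposition~\ref{prop:E}, we may start with an $E$-algebra $R$. Consider the following $R$-algebras.
\begin{enumerate}
\item For each class in $\pi_{-1}R$, the algebra $R\otimes_{E\{z_{-1}\}}E$.
\item For each class in $\pi_0R$, the algebra $R\otimes_{E\{z_0\}}E(A_0)$.
\item For each $x\in R^\flat$ with nilpotent image in $\pi_0R/\m$, the algebra $R\otimes_{E[t]}E$. Here $t$ maps to $0$ in $E$, and $E[t]\to E(k[t^{1/p^\infty}])\to R$ is defined by $x$.
\end{enumerate}
The first two kinds are good by Proposition~\ref{prop:odd} and Lemma~\ref{lem:free}. An algebra of the third kind is the dualizable module $R/t$. If $N/t=0$, then $t$ acts both invertibly and nilpotently on $N/(p,u_1,\dots,u_{n-1})$, so $N=0$. Hence these algebras are good by Proposition~\ref{prop:good}(3).

Replace $R$ by the tensor product of all these algebras, and iterate transfinitely. Stop at a regular cardinal $\kappa$ such that $\pi_*$ and $(-)^\flat$ commute with $\kappa$-filtered colimits. We obtain a good map $R\to R'$. Put $A=R'^{\,\flat}$.

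By (1), the homotopy of $R'$ is even. By (2) and (L1), the counit $E(A)\to R'$ is surjective on $\pi_0$. If $x\in A$ maps to zero in $\pi_0R'/\m$, then every root $x^{1/p^j}$ has nilpotent image, and so has zero image by (3). This says that $x=0$. Therefore $\pi_0E(A)\to\pi_0R'$ is an isomorphism modulo $\m$.

By (L2), the inverse isomorphism lifts to a map $\pi_0R'\to\pi_0E(A)$ compatible with power operations, and the composite $\pi_0E(A)\to\pi_0R'\to\pi_0E(A)$ is the identity. So the counit is also injective on $\pi_0$, and $R'\simeq E(A)$.
\end{proof}

\section{$\Map(\Z/p^r,\pic E(A))$ and $\delta E(A)$}\label{sec5}

We give $\cL^{\mathrm{op}}$ two topologies. A finite family $\{E'\to E'_i\}$ is a covering in the \emph{good topology} if $E'\to\prod E'_i$ is good. It is a covering in the \emph{arc topology} if the underlying map of perfect rings is an arc cover. Recall that $A\to A'$ is an arc cover if every map from $A$ to a valuation ring of rank at most one extends over $A'$, after a faithfully flat extension of valuation rings \cite{BM}. The functors $F_M$ preserve finite products, so they are sheaves for the good topology.

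\begin{lem}\label{lem:top}
For every ring $R$, the spectrum $F_{\Z/p^r}(R)$ is $(n+1)$-truncated. For $A\in\Perf_k$, the group $\pi_{n+1}F_{\Z/p^r}(E(A))$ is naturally the group of locally constant functions $\Spec A\to\Z/p^r$.
\end{lem}
\begin{proof}
We have $\Omega^{i+1}F_{\Z/p^r}(R)\simeq\Map_{\mathrm{CAlg}}(\Sph[B^iC_{p^r}],R)$. The space $B^{n+1}C_{p^r}$ has the $T(n)$-homology of a point \cite{CSY1}, and $E[B^nC_{p^r}]$ is a product of $p^r$ copies of $E$ \cite[Corollary 5.3.26]{HL}.
\end{proof}

\begin{lem}\label{lem:arc}
Suppose that $\Map(\Z/p,\gl(-))$ satisfies descent along every base change of $E(A)\to E(A')$. Then $A\to A'$ is an arc cover. In particular, this holds if $E(A)\to E(A')$ is good.
\end{lem}
\begin{proof}
Passing to the top homotopy group, Lemma~\ref{lem:top} shows that locally constant $\Z/p$-valued functions satisfy the sheaf condition for every perfect base change of $A\to A'$. Base changes to fields show that $\Spec A'\to\Spec A$ is surjective. We may now assume that $A$ is a perfect valuation ring of rank one.

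Suppose that no point of the generic fiber of $\Spec A'$ specializes into the closed fiber. The generic fiber is then a quasi-compact open set stable under specialization, so it is closed. Its indicator function is nonconstant and satisfies the descent condition. This is impossible, since $\Spec A$ is connected. So there is such a specialization, and a valuation ring that realizes it is a faithfully flat extension of $A$ receiving a map from $A'$.
\end{proof}

\begin{lem}\label{lem:etale}
Let $\Lambda$ be a $p$-power torsion abelian group. On $\Perf_k$, cohomology with coefficients in $\Lambda$ is the same for the good, arc and \'etale topologies.
\end{lem}
\begin{proof}
The functor $\RG_{\et}(-;\Lambda)$ is an arc sheaf \cite[Theorem 5.4]{BM}, hence a good sheaf by Lemma~\ref{lem:arc}. It is coconnective, and its $H^0$ is the constant sheaf. On affine schemes of characteristic $p$, its cohomology vanishes above degree one, and every class in degree one dies on a finite tower of Artin--Schreier extensions. These are good by Lemma~\ref{lem:free}. So in either topology, $\RG_{\et}(-;\Lambda)$ is the Eilenberg--Mac~Lane sheaf of $\Lambda$.
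\end{proof}

\begin{prop}\label{prop:local}
In the good topology, the only nonzero homotopy sheaf of $F_{\Z/p^r}$ is $\pi_{n+1}=\Z/p^r(1)$. Thus on $\cL$ we have
\[F_{\Z/p^r}(E(A))\simeq\tau_{\geq0}\Sigma^{n+1}\RG_{\et}(\Spec A;\Z/p^r(1)).\]
\end{prop}
\begin{proof}
Let $0\leq i\leq n$, and let $f\colon\Sigma^i\Z/p^r\to\pic E(A)$ represent a class in $\pi_i$. It becomes null over its Thom algebra $Mf$ (cf. \cite{ACB}, \cite[\S8]{BSY}). For an $E(A)$-module $N$, ambidexterity \cite{HL} gives
\[Mf\otimes N\simeq\colim_{B^iC_{p^r}}(f\otimes N)\simeq\lim_{B^iC_{p^r}}(f\otimes N).\]
This functor of $N$ preserves limits. It is conservative because $B^iC_{p^r}$ is affine for $i\leq n$: global sections identify local systems of modules on it with modules over its cochain algebra \cite[Theorem B]{BCSY}. So $E(A)\to Mf$ is good. By Theorem~\ref{thm:cover}, the class of $f$ dies on a good cover in $\cL$. The result follows from Lemmas~\ref{lem:top} and~\ref{lem:etale}.
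\end{proof}

\begin{prop}\label{prop:delta}
The functor $\delta$ is $n$-truncated, preserves finite products, and satisfies descent along good maps. Its homotopy sheaves on $\Perf_k$, for the good topology, are the constant sheaves $\pi_t\delta(E)$.
\end{prop}
\begin{proof}
We use the following observation. If $N$ is a spectrum, or a sheaf of spectra, with $p$-power torsion homotopy and top homotopy in degree $i$, then $\pi_i\map(\Z/p,N)$ is the $p$-torsion of $\pi_iN$, and so is nonzero.

Put $D(R)=C_n^f(\pic R)_{(p)}$, so that $\tau_{\geq1}D=\Sigma\delta$. Each $\map(V_\alpha,\pic R)$ is bounded above by Lemma~\ref{lem:Phi}(1). It is then $(n+1)$-truncated, by the observation and Lemma~\ref{lem:top}. By \eqref{eq:Cnf}, so is $D(R)$.

For a connective acyclic $M$ we have $\Map(M,\delta(R))\simeq F_{\Sigma M}(R)$. If $R\to S$ is good, then
\[\delta(R)\to\tau_{\geq0}\Tot\delta(S^{\otimes\bullet+1})\]
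is a map of bounded connective spectra with $p$-power torsion homotopy, hence of acyclic spectra. It is an equivalence on $\Map(M,-)$ for all connective acyclic $M$, so it is an equivalence. Finite products are clearly preserved.

Let $N$ be the sheafification of $A\mapsto\fib(D(E)\to D(E(A)))$. Since $\Z/p$ has finite type, $\map(\Z/p,-)$ commutes with sheafification of uniformly bounded above presheaves. By Proposition~\ref{prop:local}, the map from the constant presheaf $F_{\Z/p}(E)$ to $F_{\Z/p}$ is an isomorphism on homotopy sheaves. So $\pi_i\map(\Z/p,N)=0$ for $i\geq0$. The observation gives $\pi_iN=0$ for $i\geq0$, and therefore $D(E)\to D(E(-))$ is an isomorphism on homotopy sheaves in positive degrees.
\end{proof}

\section{Assembling the hypercovers}\label{sec6}

A \emph{good hypercover} of a ring $R$ is an augmented semicosimplicial ring $R\to R^\bullet$ whose latching maps are good. Arc hypercovers are defined in the same way. Truncated sheaves satisfy descent along hypercovers \cite[\S A.5]{SAG}. We implicitly sheafify $X_R$ in the arc topology. By definition, $R\to S$ is an arc cover exactly when $X_S\to X_R$ is an effective epimorphism.

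\begin{lem}\label{lem:goodarc}
If $\Map(\Z/p,\gl(-))$ satisfies descent along every base change of $R\to S$, then $R\to S$ is an arc cover. In particular, good maps are arc covers.
\end{lem}
\begin{proof}
Given $R\to E(A)$, choose a good map $S\otimes_RE(A)\to E(A')$. The composite $E(A)\to E(A')$ is of universal descent for this functor, so Lemma~\ref{lem:arc} applies.
\end{proof}

\begin{prop}\label{prop:assemble}
Let $F$ be a functor from rings to connective spectra which is uniformly truncated, preserves finite products, and satisfies descent along good maps. Let $\cF$ be the associated sheaf of spectra on $\cL^{\mathrm{op}}$ for the good topology. Suppose that its homotopy sheaves are constant and $p$-power torsion on $\Perf_k$. Then $\cF$ is an arc sheaf with the same homotopy sheaves, $F$ satisfies arc hyperdescent, and
\[F(R)\simeq\tau_{\geq0}\RG(X_R;\cF),\qquad\text{where }\ \RG(X_R;\cF)=\lim_{R\to E(A)}\cF(E(A)).\]
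\end{prop}
\begin{proof}
The sheaf $\cF$ has a finite Postnikov tower. By Lemma~\ref{lem:etale}, its layers are shifts of \'etale cohomology, which are arc sheaves. This gives the first claim. On $\cL$ we have $F=\tau_{\geq0}\cF$ objectwise, so there is a natural map
\begin{equation}\label{eq:compare}
F(R)\to\tau_{\geq0}\RG(X_R;\cF),
\end{equation}
which is an equivalence for $R\in\cL$.

The functor $R\mapsto X_R$ turns finite colimits into limits and arc covers into effective epimorphisms. It therefore turns arc hypercovers into hypercovers of arc sheaves. As $\cF$ is bounded above, the target of \eqref{eq:compare} satisfies arc hyperdescent.

Now let $R$ be any ring. Applying Theorem~\ref{thm:cover} to successive latching objects gives a good hypercover $R\to R^\bullet$ with all $R^j\in\cL$. It is an arc hypercover by Lemma~\ref{lem:goodarc}. Both sides of \eqref{eq:compare} satisfy descent along it, so \eqref{eq:compare} is an equivalence.
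\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmA}]
The first assertion is Proposition~\ref{prop:assemble} for $F_{\Z/p^r}$, together with Proposition~\ref{prop:local}. The identification is natural in $r$, so
\[\Map(\Q_p/\Z_p,\pic R)\simeq\tau_{\geq0}\Sigma^{n+1}\RG(X_R;\Z_p(1)).\]
The $p$-completion of $\Sph[\Z[1/p]]$ is the ring of spherical Witt vectors of $\F_p[t^{\pm1/p^\infty}]$. Spherical Witt vectors are left adjoint to the tilt \cite[\S2.1]{BSY}, so $\Map(\Z[1/p],\gl R)$ is the discrete group $(R^\flat)^\times$. The remaining assertions are the long exact sequence obtained by mapping
\[\Z\to\Z[1/p]\to\Q_p/\Z_p\]
into $\pic R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Apply Proposition~\ref{prop:assemble} to $F_{\Z/p^r}$ and, by Proposition~\ref{prop:delta}, to $\delta$. The stalks of $\mathcal I$ are given by the isomorphisms $\pi_t\delta(E)\cong\Hom(\pi_{n-t}\Sph,\Q_p/\Z_p)$ of \cite{BCSY}. The converse in (1) is Lemma~\ref{lem:goodarc}.
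\end{proof}

\begin{cor}\label{cor:sphere}
Let $R$ be $\Sph_{T(n)}$ or $\Sph_{K(n)}$. Then
\begin{align*}
\pi_i\G_m(R)&\cong H_c^{n+1-i}(\Aut(E);\Z_p(1))\qquad(i\geq1),\\
\pi_0\G_m(R)&\cong(R^\flat)^\times\oplus H_c^{n+1}(\Aut(E);\Z_p(1)).
\end{align*}
\end{cor}
\begin{proof}
In both cases $X_R$ is the terminal sheaf. It is covered by $X_E$, and $E^{\otimes(j+1)}$ is the Lubin--Tate theory of the ring of locally constant functions $\Aut(E)^j\to k$. So the cohomology of $X_R$ is continuous group cohomology. The cyclotomic character restricts to the determinant on the small stabilizer group \cite[Theorem 5.8]{CSY2}. Hence the central element $1+p$ acts on $\Z_p(1)$ by a scalar different from $1$, and the cohomology is killed by a power of $p$. Such groups have no nonzero maps to, or extensions by, $\Z[1/p]$-modules. Now apply Theorem~\ref{ThmA}.
\end{proof}

Our method does not determine the tilt, which leaves one term of the corollary open.

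\begin{ques}
Is the tilt of $\Sph_{T(n)}$ equal to $\F_p$ for $n\geq2$?
\end{ques}

\section{$\G_m$ of the ring of a Newton stratum}\label{sec7}

Let $R$, $R_0$, $G_0$ and $\cT$ be as in Theorem~\ref{ThmB}. Since $\m$ is an ideal of definition of $\pi_0R$, the ring $R$ is $K(n)$-local and every map $R\to E(A)$ is continuous. The universal property of $R$ \cite[\S\S3.1 and 6.0]{ECII} thus identifies $X_R(E(A))$ with the space of triples $(\mathbf G,\phi,\alpha)$. Here $\mathbf G$ is an oriented $p$-divisible group over $E(A)$, the map $\phi\colon R_0\to A$ is a ring homomorphism, and $\alpha\colon\phi^*G_0\simeq\mathbf G_A$ is an isomorphism.

The orientation identifies the connected--\'etale sequence of $\mathbf G$ with
\begin{equation}\label{eq:ext}
0\to\mathbf Q\to\mathbf G\to\mathbf H\to0,
\end{equation}
where $\mathbf H$ is the unique \'etale lift of $\phi^*G_0^{\et}$ and $\mathbf Q$ is the Quillen $p$-divisible group, with $\mathbf Q[p^j]=\Spec E(A)^{BC_{p^j}}$ \cite[\S\S2.5, 4.3 and 4.6]{ECII}.

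Let $Y$ be the sheaf of pairs consisting of $\phi$ and an isomorphism $\phi^*G_0^\circ\simeq\mathbf Q_A$. By Lazard's theorem, the formal group $G_0^\circ$ becomes isomorphic to that of $E$ on a pro-finite \'etale cover of $\Spec R_0$. Descent along this cover shows that $Y$ is the perfection of $\Spec R_0$, and that its cohomology with finite locally constant $p$-power torsion coefficients is the \'etale cohomology of $R_0$. We regard $\Z_p(1)$ as a local system on $\Spec R_0$ in this way.

\begin{prop}\label{prop:gerbe}
As an arc sheaf over $Y$, the stack $X_R$ is the Eilenberg--Mac~Lane object $K(\cT^\vee,2)$.
\end{prop}
\begin{proof}
Over a perfect ring, the connected--\'etale sequence splits uniquely. So $\mathbf G=\mathbf Q\oplus\mathbf H$ defines a section $\sigma$ of $X_R\to Y$.

We claim that $\sigma$ is an effective epimorphism. After a filtered colimit of finite \'etale covers, we may assume that $\mathbf H=(\Q_p/\Z_p)^h$. The lifts to $\mathbf G[p^j]$ of the standard generators of $\mathbf H[p^j]$ are classified by a finite faithfully flat $E(A)$-algebra. A splitting of \eqref{eq:ext} is a compatible system of such lifts. So \eqref{eq:ext} splits over a filtered colimit of finite faithfully flat algebras, which is good by Proposition~\ref{prop:good}. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:arc}, it splits over $E(A')$ for some arc cover $A\to A'$. The splitting reduces to the unique splitting over $A'$, so it is compatible with $\alpha$. This proves the claim.

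The sheaf of loops at $\sigma$, relative to $Y$, is the sheaf $\Hom(\mathbf H,\mathbf Q)$ of automorphisms of the split extension. Compatibility with $\alpha$ imposes no condition, since $\Hom(\mathbf H_A,\mathbf Q_A)=0$ for reduced $A$.

For a finite abelian $p$-group $M$, the map $E^{BM}\to E$ is $M$-Galois \cite[Theorem B]{BCSY}. It is good, because affineness identifies base change along it with the fiber functor on local systems. Its \v Cech nerve is the bar construction of $M$, so $\Spec E^{BM}$ represents the sheaf $BM$, naturally in $M$. Passing to filtered colimits of these good maps gives the same statement for the profinite group $\Z_p^h$. Now $\Hom(\mathbf H,\mathbf Q)=\lim_j\Hom(\cT/p^j,\mathbf Q)$, and locally $\Hom(\cT/p^j,\mathbf Q)=\Spec E(A)^{B(\cT^\vee/p^j)}$. Hence $\Hom(\mathbf H,\mathbf Q)\simeq B\cT^\vee$.

Thus $X_R$ is pointed and connected over $Y$, with loop sheaf $K(\cT^\vee,1)$.
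\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Locally on $Y$, the sheaf $K(\cT^\vee,2)$ is the double bar construction of the profinite group $\Z_p^h$. Its cohomology with coefficients in $\Z/p^r$, relative to $Y$, is therefore
\[\colim_iH^*(K((\Z/p^i)^h,2);\Z/p^r)\cong H^*(K(\Z^h,2);\Z/p^r).\]
This is the symmetric algebra on the classes of degree two. So the higher direct images of $\Z/p^r$ along $X_R\to Y$ are $\Sym^j(\cT)/p^r$ in degree $2j$, and zero in odd degrees.

The affine $\F_p$-scheme $\Spec R_0$ has $p$-cohomological dimension at most one, so the Leray spectral sequence degenerates. As $r$ varies, the groups $H^0$ are finite and the transition maps on $H^1$ are surjective. Passing to the limit gives
\[H^{2j+i}(X_R;\Z_p(1))\cong H^i_{\et}\big(R_0;\Sym^j(\cT)\otimes\Z_p(1)\big),\qquad i=0,1.\]

Finally, $R^\flat=R_0^\flat$. The map $H^n(X_R;\Z_p(1))\to(R^\flat)^\times$ of Theorem~\ref{ThmA} sends a map $\Q_p/\Z_p\to\gl R$ to the resulting system of $p$-power roots of unity in $R_0$. It is trivial because $R_0$ is reduced. The theorem now follows from Theorem~\ref{ThmA}.
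\end{proof}

\begin{cor}\label{cor:question}
At every prime, the units of $\pi_0L_{K(1)}L_{K(2)}\TMF$ annihilated by $\theta$ are exactly the Teichm\"uller lifts.
\end{cor}
\begin{proof}
Take $n=1$ and $R=L_{K(1)}E_2$, where $E_2$ is attached to a supersingular elliptic curve over $k$. This is the ring of a Newton stratum with $R_0=k(\!(u_1)\!)$ \cite{BMR}. A height one root of unity of order $p^r$ is a character of $\mathbf Q[p^r]$, so the Weil pairing gives $\Z_p(1)\cong\cT$. By Igusa's theorem, the monodromy of $\cT$ over $k(\!(u_1)\!)$ is all of $\Z_p^\times$ (cf. \cite[\S4.3]{Kat}). The entry of degree $0$ in Theorem~\ref{ThmB} is therefore $H^0_{\et}(R_0;\cT^{\otimes2})=0$, and
\[\pi_0\G_m(R)=(R_0^\flat)^\times=k^\times.\]
By the $\theta$-sequence of \cite[\S4]{LL}, every unit of $\pi_0R$ annihilated by $\theta$ lifts to $\pi_0\G_m(R)$. So it is a root of unity of order prime to $p$.

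By \cite[\S6]{LL}, the ring $\pi_0L_{K(1)}L_{K(2)}\TMF$ is a finite product of complete discrete valuation rings with uniformizer $p$. Each factor embeds into such a ring $\pi_0R$, compatibly with $\theta$. Hence a unit annihilated by $\theta$ is a root of unity of order prime to $p$, that is, a Teichm\"uller lift. Conversely, these lifts come from the tilt, so they are strict and are annihilated by $\theta$.
\end{proof}

\end{document}
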